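\documentclass{amsart}

\usepackage{amsmath,amssymb,amsthm,amsfonts}
\usepackage{enumerate}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\F}{\mathcal{F}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fo}{\mathfrak{o}}
\newcommand{\fk}{\mathfrak{k}}
\newcommand{\so}{\mathfrak{so}}
\newcommand{\Fr}{\mathrm{Fr}}
\newcommand{\id}{\mathrm{id}}
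\newcommand{\supp}{\operatorname{supp}}
\newcommand{\ol}{\overline}

\title[Singular Riemannian foliations are orbit foliations]{Singular Riemannian foliations are orbit foliations of Lie groupoids}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the leaves of any singular Riemannian foliation on a complete manifold are the orbits of a Hausdorff Lie groupoid. Around each closed saturated submanifold of a stratum, the first order approximation of this groupoid recovers the linearized foliation. We also show that in general no proper groupoid has these orbits, even when the foliation is orbit-like and all its leaves are compact.
\end{abstract}

\maketitle

\section{Introduction}

The leaves of a regular foliation are the orbits of a Lie groupoid, its holonomy groupoid, and much of the transverse geometry of foliations is phrased in these terms. For singular foliations the situation is less satisfactory. Androulidakis and Skandalis \cite{AS} attach a groupoid to each locally finitely generated involutive module of vector fields, but it is usually not smooth. If the foliation is given only as a partition into leaves, such a module need not even exist \cite{Hermann}.

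Alexandrino, Inagaki, de Melo and Struchiner \cite{AIMS} studied this question for singular Riemannian foliations. They constructed a Lie groupoid for the \emph{linearization} of the foliation near a closed saturated submanifold of a stratum, and left open whether the foliation itself comes from a Lie groupoid. The purpose of this paper is to show that it always does, and globally.

\subsection*{Lie Groupoids for Singular Riemannian Foliations}

A partition $\F$ of a manifold $M$ into connected immersed submanifolds, the \emph{leaves}, is a \emph{singular foliation} if the smooth vector fields tangent to the leaves span the tangent space of each leaf at each point. A metric is \emph{adapted} to $\F$ if a geodesic orthogonal to the leaves at one point is orthogonal to them at all its points. A singular foliation with an adapted metric is a \emph{singular Riemannian foliation} (SRF).

Several classes of SRF were known to be orbit foliations of Lie groupoids. Besides regular foliations and isometric actions, there are the leaf closures of regular Riemannian foliations and, in a tube, the foliations that agree with their linearization \cite{AIMS}. By de Melo, Ribeiro dos Santos and Struchiner \cite{MRS}, the last condition means that the infinitesimal foliations are homogeneous. There are infinitely many inhomogeneous infinitesimal foliations \cite{FKM,Radeschi}. For one of them, the octonionic Hopf foliation of $\R^{16}$, Nahari and Strobl \cite{NS} found a Lie groupoid by an explicit computation with octonions. We are not aware of an earlier general result, even near a point.

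The next example contains the first idea of our construction.

\begin{example}\label{ex:cone}
Let $\F$ be a SRF on Euclidean space $\R^n$ whose only singular leaf is $\{0\}$. Away from the origin, the Bott connection defines a Lie algebroid $T\F\ltimes\nu\F$ whose orbits are the leaves. Its underlying bundle is the tangent bundle, which extends over $0$, although its anchor and bracket in general do not. Multiply both by a positive function of $|x|$ that decays fast enough at $0$. Since $|x|$ is constant on leaves, the result is still a Lie algebroid. It now extends smoothly to $\R^n$, and its orbits are the leaves of $\F$.
\end{example}

Along a singular leaf of positive dimension one cannot rescale everything. We keep the algebroid of the linearized foliation and rescale only a complement of it, as in the deformation to the normal cone (see \cite{DS}). To do so at all strata simultaneously, we realize these algebroids as nested subalgebroids of the Atiyah algebroid of the orthonormal frame bundle of $M$. This leads to our main result.

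\begin{theorem}\label{thm:main}
Let $\F$ be a singular Riemannian foliation on a complete connected Riemannian manifold $M$ of dimension $n$. Then there is a Hausdorff, source-connected Lie groupoid $\G\rightrightarrows M$ whose orbits are exactly the leaves of $\F$. As a vector bundle, its Lie algebroid is isomorphic to $TM\oplus\wedge^2TM$, of rank $n(n+1)/2$.
\end{theorem}

Nothing is assumed about compactness of $M$, closedness of the leaves, or the infinitesimal foliations. The image of the anchor gives the following.

\begin{corollary}\label{cor:module}
Every SRF on a complete connected manifold is the leaf partition of a finitely generated involutive module of vector fields.
\end{corollary}

When the infinitesimal foliations have closed leaves, the module of all tangent vector fields is locally finitely generated \cite[Theorem E]{MRS}. The module in Corollary \ref{cor:module} is in general smaller, but it exists without that hypothesis.

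\subsection*{The First Order Approximation}

Let $B$ be a closed saturated submanifold contained in a stratum. The linearizations along $B$ of the vector fields tangent to $\F$ generate the \emph{linearized foliation} $\F^\ell$ of the normal bundle $\nu B$. Its leaves are the orbits of the linear holonomy groupoid of \cite{AIMS}, which was proposed there as the first order approximation of a hypothetical groupoid for $\F$. At the level of orbits, our groupoid confirms this for all $B$ at once.

\begin{theorem}\label{thm:linear}
The groupoid $\G$ of Theorem \ref{thm:main} can be chosen so that, for every closed saturated submanifold $B$ contained in a stratum, the normal representation of $\G|_B$ is orthogonal and the orbits of $\G|_B\ltimes\nu B$ are the leaves of $\F^\ell$.
\end{theorem}

Unlike the linear holonomy groupoid, $\G$ depends on choices, and we claim no minimality property for it.

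\subsection*{Proper Groupoids}

The orbit foliation of a proper Lie groupoid is a SRF \cite{PPT}. Its leaves are closed and it is \emph{orbit-like}, that is, its infinitesimal foliations come from compact groups (see \cite{AR2}). Near a compact leaf these conditions also suffice for a proper model \cite[Corollary D]{MRS}. One might therefore expect that under these conditions the groupoid of Theorem \ref{thm:main} can be taken proper. This is false.

\begin{theorem}\label{thm:proper}
The round sphere $S^{31}$ carries an orbit-like SRF with compact leaves which is not the orbit foliation of any proper Lie groupoid.
\end{theorem}

\subsection*{Organization of the Paper}

Section \ref{sec:prelim} collects preliminary facts. In Section \ref{sec:tubes} we describe the linear model along a stratum and construct compatible tubes around all strata. The Lie algebroid is built in Section \ref{sec:algebroid}. In Section \ref{sec:groupoid} we integrate it and prove Theorems \ref{thm:main} and \ref{thm:linear}. Section \ref{sec:proper} contains the proof of Theorem \ref{thm:proper}.

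\section{Preliminaries}\label{sec:prelim}

\subsection{A few facts about SRF}

We write $T\F$ for the union of the tangent spaces of the leaves. A vector field is \emph{tangent} if it takes values in $T\F$. A local diffeomorphism is \emph{foliated} if it carries tangent spaces of leaves onto tangent spaces of leaves, and a vector field is \emph{foliated} if its local flow is. Tangent fields are foliated, and the bracket of a foliated field with a tangent field is tangent. A function is \emph{basic} if it is locally constant along the leaves. A set is \emph{saturated} if it is a union of leaves. A foliated diffeomorphism between saturated open sets maps leaves onto leaves.

Let $(M,g,\F)$ be a complete connected SRF and let $m$ be the largest dimension of a leaf. The \emph{stratum} $\Sigma_j$ is the union of the leaves of dimension $j$. The set $M_j=\bigcup_{k\ge j}\Sigma_k$ is open, and $\Sigma_j$ is closed in $M_j$. We use the following two results.

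\begin{enumerate}
\item[(F1)] Each $\Sigma_j$ is an embedded submanifold, on which $\F$ is a regular Riemannian foliation for the induced metric, and $\Sigma_m$ is open and dense \cite[Section 6.2]{Molino}.
\item[(F2)] The closure of each leaf is an embedded submanifold \cite{Molino,AR1}.
\end{enumerate}

The components of $\Sigma_j$ may have different dimensions, so ranks of bundles over $\Sigma_j$ are only locally constant. Empty strata are skipped.

The three lemmas below are essentially known (see \cite{Molino,MR}). We include proofs because we need them for strata and leaves that are not closed.

\subsubsection{Adapted metrics}

For any singular foliation, the annihilator $Z$ of $T\F$ is a closed subset of the cotangent bundle. Let $\cN$ be the sheaf of functions on the cotangent bundle whose local Hamiltonian flows preserve $Z$. For a vector field $Y$ put $p_Y(\xi)=\xi(Y)$. By definition, $Y$ is foliated if and only if $p_Y\in\cN$, and a metric is adapted if and only if $\frac12|\xi|^2\in\cN$.

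\begin{lemma}\label{lem:ham}
The sheaf $\cN$ contains the basic functions and is closed under sums, products, Poisson brackets and $C^\infty_{\mathrm{loc}}$ limits. For an adapted metric, the gradient of a locally defined smooth basic function is foliated.
\end{lemma}

\begin{proof}
By the Bony--Brezis theorem \cite{Bony,Brezis}, the local flow of a vector field preserves a closed set in both time directions if and only if the field is orthogonal to all exterior normals of the set. This condition is pointwise and linear, so such fields form a $C^\infty$-module closed under limits. They are also closed under brackets, a bracket being a limit of difference quotients along a flow. This gives the closure properties. A basic function $u$ has the flow $\xi\mapsto\xi-t\,du$, which preserves $Z$. Finally, $\{\frac12|\xi|^2,u\}=\pm p_{\nabla u}$.
\end{proof}

\subsubsection{Saturated sets}

\begin{lemma}\label{lem:sat}
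Let $(M,g,\F)$ be a complete connected SRF.
\begin{enumerate}[(a)]
\item The distance to a nonempty closed saturated set is basic.
\item The leaf closures partition $M$. They form a locally compact separable metric space, whose open sets correspond to the saturated open subsets of $M$.
\item Every cover of a saturated open set by saturated open sets has a subordinate smooth basic partition of unity.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Let $C$ be the set and let $c$ be a curve in a leaf. A minimal segment from $c(t)$ to $C$ is orthogonal to the leaf through its endpoint, hence to $\dot c(t)$. By the first variation formula, $d(c(t+s),C)\le d(c(t),C)+o(s)$. So the Lipschitz function $d(c(\cdot),C)$ is constant.

(b) Leaf closures are invariant under the flows of tangent fields, so they are saturated. By (a) they are equidistant, so they partition $M$ and form a metric space whose closed balls are images of closed balls of $M$. A saturated set containing the $\delta$-ball about $x$ contains every point at distance less than $\delta$ from $\ol{L_x}$. This identifies the open sets.

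(c) The set of points near which $d(\cdot,\ol L)^2$ is smooth is open. It is invariant under the flows of tangent fields, hence saturated, and it contains $\ol L$ by (F2). So it contains a ball about $\ol L$ in the space of leaf closures. This yields smooth basic bump functions with arbitrarily small supports in that space, and (c) follows as usual.
\end{proof}

In particular, saturated open sets contain the closures of their leaves, and the usual shrinking and cutoff arguments can be carried out with saturated sets and basic functions.

\subsubsection{Saturated tubes}

In a vector bundle, $h_t$ denotes multiplication by $t$. A subset is \emph{star-shaped} if it is preserved by $h_t$ for all $t\in[0,1]$.

\begin{lemma}\label{lem:tube}
Let $\Sigma=\Sigma_j$ be a stratum of a complete SRF, with normal bundle $\pi:E\to\Sigma$. There is a singular foliation $\F_E$ on $E$, invariant under $h_t$ for $t>0$, such that $\exp$ is a foliated diffeomorphism from a saturated star-shaped open neighbourhood of the zero section onto a saturated open neighbourhood of $\Sigma$. The function $|v|^2$ is basic, and $\pi$ maps leaves into leaves.
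\end{lemma}

\begin{proof}
Let $C=\bigcup_{k\le j}\Sigma_k$ and $\varrho=d(\cdot,C)$. As above, the set $N$ of points near which $\varrho^2$ is smooth is open and saturated, and it contains $\Sigma$. Put $R=\frac12\nabla\varrho^2$. Each $x\in N$ has a unique nearest point in $C$, namely $q(x)=\exp_x(-R_x)$. If $x'\in L_x$, then $d(x',\ol{L_{q(x)}})=\varrho(x')$ by Lemma \ref{lem:sat}(a), so $q(x')\in\ol{L_{q(x)}}$. Hence $U=q^{-1}(\Sigma)=q^{-1}(M_j)$ is open and saturated.

Let $\kappa(x)\in E$ be the initial velocity of the minimal segment $[0,1]\to M$ from $q(x)$ to $x\in U$. Then $\kappa$ is smooth and $\exp\circ\kappa=\id$, so $\kappa$ is a diffeomorphism onto an open set $\Omega\subset E$. An interior point of such a segment is not focal and has a unique nearest point in $C$, so $\varrho$ is smooth near it. Thus $\Omega$ is star-shaped.

The field $R$ corresponds to the Euler field of $E$, and it is foliated by Lemma \ref{lem:ham}. So $\exp^*\F$ extends by homotheties to a foliation $\F_E$, for which $|v|^2$ is basic. Let $c$ be a curve in a leaf of $\F_E$ with $c([0,1))\subset\Omega$. Then $x=\exp c(1)$ lies in the closure of a leaf of $U$, hence in $U$, and $\varrho(x)=|c(1)|$. Therefore $c(1)=\kappa(x)\in\Omega$. This shows that $\Omega$ is saturated.

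Finally, let $P$ be a small plaque through $b\in\Sigma$. Near $b$, the function $d(\cdot,P)^2$ is basic, since its gradient is tangent to geodesics normal to $P$. So the condition $d(x,P)=\varrho(x)$, which says that $q(x)\in P$, is preserved along the leaves near $b$. By homothety, $d\pi(T\F_E)\subset T\F$ on all of $E$.
\end{proof}

If $\Omega\subset E$ is open and saturated, then so is its \emph{core}
\[
\Omega^*=\{v: tv\in\Omega\text{ for all }t\in[0,1]\},
\]
which is star-shaped.

For a vector field $Y$ tangent to $\Sigma$, the \emph{linearization} $Y^\ell=\lim_{t\to0}h_t^*Y$ generates the flow induced by $Y$ on $E=TM|_\Sigma/T\Sigma$. If $Y$ is tangent, or foliated, then so is $Y^\ell$.

\subsection{A few facts about Lie groupoids and Lie algebroids}\label{ssec:groupoids}

Arrow manifolds are not assumed Hausdorff unless we say so. A Lie groupoid is Hausdorff if and only if its units form a closed set. If a compact group acts freely on a Hausdorff Lie groupoid by automorphisms, the quotient is a Hausdorff Lie groupoid (see \cite[Section 2.2]{AIMS}).

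For a Euclidean vector bundle $V$, we write $\fo(V)$ for its Atiyah algebroid and $\rho$ for the anchor. Its sections can be viewed as derivations of $V$ compatible with the metric, as linear vector fields on $V$ annihilating $|v|^2$, or as invariant vector fields on the orthonormal frame bundle. The kernel of $\rho$ is $\so(V)$. A wide subalgebroid $A$ of a Lie algebroid $\A$ acts on $\A/A$ through the bracket; this is the \emph{Bott representation}.

We will use the following result of Debord \cite{Debord}; see also \cite[Theorem 2.6]{DLN}.

\begin{theorem}[Debord]\label{thm:debord}
Suppose that the anchor of a Lie algebroid is injective over a dense open set. Then the algebroid is integrated by a source-connected Lie groupoid in which every smooth local section $\varsigma$ of $s$ with $t\circ\varsigma=\id$ takes values in the units. This groupoid is unique up to isomorphism.
\end{theorem}

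\section{Semi-local Models along the Strata}\label{sec:tubes}

\subsection{The linear model}

Fix a stratum $\Sigma=\Sigma_j$, and let $(E,\F_E)$ be as in Lemma \ref{lem:tube}. The objects in the next proposition go back to \cite{AR1}; see also \cite{AIMS,MS}.

\begin{proposition}\label{prop:model}
\begin{enumerate}[(a)]
\item The linear vector fields tangent to $\F_E$ are the sections of a Lie subalgebroid $\fa\subset\fo(E)$, and $\rho(\fa)=T\F|_\Sigma$.
\item There is a splitting $\sigma:T\Sigma\to\fo(E)$ of $\rho$ such that $\sigma(T\F|_\Sigma)\subset\fa$ and $\sigma(\nabla y)$ is foliated for every local basic function $y$ on $\Sigma$.
\item There is a complete metric $\bar g$ on $E$, adapted to $\F_E$, whose normal exponential map along any stratum of $\F_E$ is $(v,w)\mapsto v+w$, with $w$ vertical. This map is equivariant under the flows of the sections of $\fa$.
\end{enumerate}
\end{proposition}

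\begin{proof}
For a $1$-form $\alpha$ on $\Sigma$, put $\sigma_0(\alpha^\sharp)=((\pi^*\alpha)^\sharp)^\ell$, where the second $\sharp$ refers to $\exp^*g$. This is $C^\infty(\Sigma)$-linear in $\alpha$. The field $(\pi^*\alpha)^\sharp$ is orthogonal to the fibers, so it annihilates $|v|^2$, and it equals $\alpha^\sharp$ along $\Sigma$. Thus $\sigma_0$ is a splitting of $\rho$. If $y$ is basic then so is $\pi^*y$, and $\sigma_0(\nabla y)$ is foliated by Lemma \ref{lem:ham}.

Let $\fa_b$ be the space of linear vector fields along $E_b$ that are tangent to $\F_E$. They annihilate $|v|^2$, so $\fa_b\subset\fo(E)_b$. Linearizing tangent fields shows that $\rho(\fa_b)=T_b\F$. These linearizations and the fields $\sigma_0(\nabla y)$ are linear and foliated, and their projections span $T_b\Sigma$. Composing their flows carries $\fa_b$ onto $\fa_{b'}$, smoothly in $b'$ near $b$. So $\fa$ is a subbundle, and its sections are closed under brackets. This proves (a). For (b), let $\sigma$ be $\sigma_0$ on the orthogonal complement of $T\F|_\Sigma$, and any lift to $\fa$ on $T\F|_\Sigma$.

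For (c), use Lemma \ref{lem:sat} to choose a smooth basic function $u\ge1$ on $\Sigma$ with $u\ge1/d(\cdot,M\setminus M_j)$. Then $u^2g|_\Sigma$ is complete. So is the Sasaki metric $\bar g$ defined by $u^2g|_\Sigma$, the fiber metric and the connection $\sigma$. Locally, twice its Hamiltonian is
\[
\big|\xi|_{\ker d\pi}\big|^2+u^{-2}\Big(\sum_c p_{\sigma(X_c)}^2+\sum_{a,b}G_{ab}\,p_{\sigma(\nabla y_a)}\,p_{\sigma(\nabla y_b)}\Big).
\]
Here $(X_c)$ is an orthonormal frame of $T\F|_\Sigma$, the $y_a$ are transverse coordinates for $\F|_\Sigma$, and $(G_{ab})$ is the inverse of the Gram matrix of the $\nabla y_a$, which is basic by (F1). The first term is the limit as $t\to0$ of $t^2|\xi|^2_t$, where $|\cdot|_t$ is the cometric of the adapted metric $h_t^*\exp^*g$. By Lemma \ref{lem:ham}, the whole expression lies in $\cN$. So $\bar g$ is adapted.

The horizontal distribution is spanned by foliated fields, so it is tangent to every stratum $S$ of $\F_E$. Hence the normal space of $S$ at $v\in E_b$ is the orthogonal complement of $T_vS\cap E_b$ in $E_b$. The fibers are flat and totally geodesic, which gives the formula for the normal exponential map. The flows of sections of $\fa$ preserve $S$ and are linear isometries between fibers, which gives equivariance.
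\end{proof}

\subsection{Compatible tubes}

We write $E_j$, $\F_j$, $\fa_j$ for the objects attached to $\Sigma_j$, and put $\X_j=\Gamma(\fa_j)$.

\begin{definition}
Let $W$ be a saturated open subset of $\Sigma_j$. A \emph{tube over $W$} is a foliated diffeomorphism $\tau$ from a saturated open subset of $(E_j,\F_j)$, meeting the zero section in $W$, onto a saturated open subset of $M$. We require $\tau$ to be the identity on $W$ and to induce the identity on the normal bundle of $W$.
\end{definition}

A tube $\tau_j$ over $\Sigma_j$, with image $U_j\subset M_j$, transports to $U_j$ the projection $\pi_j:U_j\to\Sigma_j$, the basic function $r_j=|v|^2$, the vector fields in $\X_j$, and the vertical bundle $\K_j=\ker d\pi_j\cong\pi_j^*E_j$ with its metric $|\cdot|_j$.

For $i<j$, we call $\tau_i$ and $\tau_j$ \emph{compatible} if, on $U_i\cap U_j$, we have $\K_j\subset\K_i$ and every field in $\X_i$ agrees locally with a field in $\X_j$. This property survives shrinking the tubes.

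\begin{proposition}\label{prop:tubes}
There are pairwise compatible tubes $\tau_0,\dots,\tau_m$ over $\Sigma_0,\dots,\Sigma_m$.
\end{proposition}

This is a version of the control data of Thom and Mather. Foliated Thom--Mather systems on compact manifolds were constructed in \cite{RSW}. Here we also need the condition on the fields $\X_i$, and the tubes must remain saturated when the leaves are not compact. For this reason we glue tubes as follows.

Let $\tau$ be a tube over $\Sigma_j$, let $\tau'$ be a tube over $W$, and let $\lambda:\Sigma_j\to[0,1]$ be smooth and basic with support in $W$. The map $\theta=\tau^{-1}\tau':\Omega_1\to\Omega_2$ is a foliated diffeomorphism between saturated open sets. The maps $\theta_t=h_t^{-1}\theta h_t$ form a smooth family on $\Omega_1^*$ for $t\in[0,1]$, with $\theta_0=\id$, and likewise for their inverses on $\Omega_2^*$. Put
\[
\Theta(v)=\theta_{\lambda(\pi v)}(v)\quad\text{on }\Omega_1^*,\qquad \Theta=\id\quad\text{off }\pi^{-1}(\supp\lambda).
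\]

\begin{lemma}\label{lem:glue}
The map $\tau\circ\Theta$ restricts to a tube over $\Sigma_j$.
\end{lemma}

\begin{proof}
The function $\mu(w,t)=\lambda(\pi\,\theta_t^{-1}w)$ on $\Omega_2^*\times[0,1]$ is basic in $w$, and it is independent of $t$ for $w\in W$. Hence
\[
\Omega_3=\{w\in\Omega_2^*:\ \max_t|\partial_t\mu(w,t)|<1\}
\]
is a saturated open neighbourhood of $W$. For $w\in\Omega_3$ the equation $t=\mu(w,t)$ has a unique solution $t(w)\in[0,1]$, which is smooth and basic in $w$. Put $\Xi(w)=\theta_{t(w)}^{-1}(w)$. If $v\in\Omega_1^*$ and $\Theta(v)\in\Omega_3$, then $t(\Theta v)=\lambda(\pi v)$ by uniqueness. It follows that $\Theta$ and $\Xi$ are mutually inverse between
\[
\Omega_4=\{v\in\Omega_1^*:\Theta v\in\Omega_3\}\quad\text{and}\quad\{w\in\Omega_3:\Xi w\in\Omega_1^*\}.
\]
On each leaf these maps agree with a single $\theta_t^{\pm1}$. So both open sets are saturated, and $\Theta$ is a foliated diffeomorphism between them.

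If $v\in\Omega_4$ and $\pi(\Theta v)\notin\supp\lambda$, then $t(\Theta v)=0$, so $\Theta v=v$. Thus $\Theta$ remains injective on $\Omega_4\cup\pi^{-1}(\Sigma_j\setminus\supp\lambda)$. Like each $\theta_t$, it fixes the zero section and induces the identity on its normal bundle.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:tubes}]
Suppose that $\tau_0,\dots,\tau_{j-1}$ are pairwise compatible. For $k<j$, call a tube $\tau$ of $E_j$ \emph{$k$-adapted at} $b\in\Sigma_j\cap U_k$ if, on a saturated open neighbourhood $\Omega$ of $b$ in $E_j$ with $\tau(\Omega)\subset U_k$,
\begin{equation}\label{eq:adapted}
\pi_k\circ\tau=\pi_k\circ\pi,\qquad \tau^*X=X^\ell\quad\text{for all }X\in\X_k.
\end{equation}
The linearization $X^\ell$ along $\Sigma_j$ does not depend on $\tau$, and it is a local section of $\fa_j$. We may take $\Omega$ star-shaped. Then \eqref{eq:adapted} says that the image under $\tau$ of the Euler field lies in $\K_k$ and commutes with $\X_k$.

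\emph{Step 1: for each $i<j$ there is a tube $\tau^{i}$ over $W=\Sigma_j\cap U_i$ which is $k$-adapted at all points of $W\cap U_k$, for every $k\le i$.}

Apply Lemma \ref{lem:tube} to each component of $(E_i,\bar g,\F_i)$ and its $j$-dimensional leaves. Keep the core of the part that is mapped into the domain of $\tau_i$, compose with $\tau_i$, and identify normal bundles by $d\tau_i$. The resulting map $\tau^i$ has all the properties of a tube over $W$, but for some homothety-invariant foliation $\F'$ of $E_j|_W$.

We claim that $\F'=\F_j$. The map $\theta=\exp^{-1}\circ\,\tau^i$ carries $\F'$ to $\F_j$, and so do the maps $h_t^{-1}\theta h_t$, which converge smoothly to the identity as $t\to0$. The annihilator of $T\F_j$ is closed, so it contains the annihilator of $T\F'$. The same argument for $\theta^{-1}$ gives the reverse inclusion.

By Proposition \ref{prop:model}(c), the Euler field of $\tau^i$ lies in $\K_i$ and commutes with $\X_i$. By compatibility of $\tau_k$ and $\tau_i$, over $U_k$ it lies in $\K_k$ and commutes with $\X_k$.

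\emph{Step 2: gluing.} For $i<j$ choose a saturated open neighbourhood $U_i'$ of $\Sigma_i$ whose closure $C_i$ in $M_i$ is contained in $U_i$. Start with the tube $\tau=\exp$. For $i=0,\dots,j-1$ in turn, glue $\tau^i$ into $\tau$ by Lemma \ref{lem:glue}, using a function $\lambda$ supported in $\Sigma_j\cap U_i$ and equal to $1$ on a saturated neighbourhood of $\Sigma_j\cap C_i$. We claim that after the $i$-th gluing the tube is $k$-adapted at all points of $\Sigma_j\cap C_k$, for every $k\le i$.

For $k=i$ the new tube equals $\tau^i$ near these points. Let $k<i$ and $b\in\Sigma_j\cap C_k$. If $b\notin\supp\lambda$, nothing changes near $b$. Otherwise both $\tau$ and $\tau^i$ are $k$-adapted at $b$. Then, on a saturated star-shaped neighbourhood of $b$, the map $\theta=\tau^{-1}\tau^i$ preserves $\pi_k\circ\pi$ and the fields $X^\ell$ for $X\in\X_k$. These objects are homothety invariant, so each $\theta_t$ preserves them too. Since $X^\ell(\lambda\circ\pi)=0$, so does $\Theta$. This proves the claim.

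\emph{Step 3: shrinking.} Let $\tau_j$ be the final tube. For each $i<j$, equation \eqref{eq:adapted} with $k=i$ holds on a saturated open set $\Omega'_i$ containing $\Sigma_j\cap C_i$. Remove from $U_j$ the sets $(C_i\cap M_j)\setminus\tau_j(\Omega_i')$, which are saturated, closed in $M_j$ and disjoint from $\Sigma_j$. Replace each $U_i$ by $U_i'$. Now \eqref{eq:adapted} holds over $U_i\cap U_j$, so $\tau_i$ and $\tau_j$ are compatible.
\end{proof}

\section{The Lie Algebroid of a SRF}\label{sec:algebroid}

Fix compatible tubes. Let $V$ denote the Euclidean vector bundle $(TM,g)$, and let
\[
\A=\fo(V)\cong TM\oplus\wedge^2TM.
\]

\subsection{Nested subalgebroids}

Each $X\in\X_j$ acts on $\K_j$ by the Lie derivative $L_X$, which preserves $|\cdot|_j$. This embeds the action algebroid $\pi_j^*\fa_j$ in $\fo(\K_j)$.

Let $e:\K_j\to V|_{U_j}$ be an isometric embedding, and let $\mathcal W$ be the orthogonal complement of its image. A local section $D$ of $\A$ \emph{covers} $X\in\X_j$ if
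\[
\rho(D)=X,\qquad D(es)=e[X,s]\quad\text{for all }s\in\Gamma(\K_j).
\]
Such sections span the Lie subalgebroid
\[
A(e)=\pi_j^*\fa_j\times_{TU_j}\fo(\mathcal W)\subset\A|_{U_j}.
\]
We have $\rho(A(e))\subset T\F$, with equality along $\Sigma_j$. Let $\fk_j=\fa_j\cap\so(E_j)$.

\begin{lemma}\label{lem:bott}
As representations of $A(e)$,
\begin{equation}\label{eq:bott}
\A/A(e)\cong\operatorname{Hom}(\K_j,\mathcal W)\oplus\K_j\oplus\big(\so(\K_j)/\pi_j^*\fk_j\big)\oplus\pi_j^*\nu(\F|_{\Sigma_j}).
\end{equation}
On the first three summands the action is induced by the action on $V=e\K_j\oplus\mathcal W$, and on the last it is induced by the Bott connection of $\F|_{\Sigma_j}$. In particular, $\A/A(e)$ has an invariant metric.
\end{lemma}

\begin{proof}
We drop the index $j$. The algebroid $\A$ is the direct sum of $\operatorname{Hom}(\K,\mathcal W)$ and $\fo(\K)\times_{TU}\fo(\mathcal W)$, and brackets with $A(e)$ preserve both summands. The quotient of the second summand by $A(e)$ is $\fo(\K)/\pi^*\fa$.

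Next, $\fo(\K)=\K\oplus\pi^*\fo(E)$. Here a vertical field $s$ acts by the flat derivative $\partial_s$ along the fibers, and a linear field $Y$ acts by $L_Y$. This decomposition is invariant, since $[L_X,\partial_s]=\partial_{[X,s]}$ and $[L_X,L_Y]=L_{[X,Y]}$.

Finally, $\fo(E)/\fa=\so(E)/\fk\oplus\sigma\big((T\F|_\Sigma)^\perp\big)$. For $y$ basic, $\sigma(\nabla y)$ is linear and foliated, so its bracket with a section of $\fa$ is a section of $\fa$. Thus these fields are parallel in $\fo(E)/\fa$, and the second summand is isomorphic to $\nu(\F|_\Sigma)$ with its Bott connection. This proves \eqref{eq:bott}. The first three summands inherit invariant metrics from $V$, and the last has one by (F1).
\end{proof}

Given a subalgebroid $A_i\subset\A|_{U_i}$, we call an endomorphism $S$ of $\A$ \emph{$i$-invariant} on an open subset of $U_i$ if, on that subset,
\[
S|_{A_i}=\id,\qquad [a,Sb]-S[a,b]\in\Gamma(A_i)\quad\text{for all }a\in\Gamma(A_i),\ b\in\Gamma(\A).
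\]
The second condition says that $S$ commutes with the Bott representation on $\A/A_i$. Every projection onto $A_i$ is $i$-invariant. Suppose that $\rho(A_i)\subset T\F$. If $S$ and $S'$ are $i$-invariant and $f$ is basic, then $SS'$ and $fS+(1-f)S'$ are $i$-invariant.

\begin{proposition}\label{prop:nested}
After shrinking the tubes, there are subalgebroids $A_j=A(e_j)$ over $U_j$ and projections $\Pi_j:\A|_{U_j}\to A_j$ such that, for $i<j$, on $U_i\cap U_j$ we have $A_i\subset A_j$ and $\Pi_j$ is $i$-invariant.
\end{proposition}

\begin{proof}
We argue by induction on $j$. Along with the $A_i$ and $\Pi_i$ for $i<j$, we construct over $M_j$ an isomorphism $\psi_j:TM\to V$ and a fiber metric $\gamma_j$ on $\A$. They will satisfy the following on $U_i\cap M_j$, for every $i<j$.
\begin{enumerate}
\item[(1)] If a section $D$ of $A_i$ covers $X\in\X_i$, then $D(\psi_js)=\psi_j[X,s]$ for all $s\in\Gamma(\K_i)$.
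\item[(2)] The quotient metric induced by $\gamma_j$ on $\A/A_i$ is invariant under $A_i$.
\end{enumerate}
We start with $\psi_0=\id$ and any $\gamma_0$.

Put $g_j=\psi_j^*g$. Let $T$ be the positive $g_j$-symmetric automorphism of $TM|_{U_j}$ which is the identity on the $g_j$-orthogonal complement of $\K_j$ and satisfies $g_j(Ts,Ts)=|s|_j^2$ for $s\in\K_j$. Define $e_j=\psi_jT|_{\K_j}$ and $A_j=A(e_j)$. Let $\Pi_j$ be the $\gamma_j$-orthogonal projection onto $A_j$, and put $Q_j=\id-\Pi_j$.

Let $i<j$ and $X\in\X_i$, and work on $U_i\cap U_j$. By (1), $L_X$ preserves $g_j|_{\K_i}$. By compatibility, it preserves $\K_j\subset\K_i$ and $|\cdot|_j$. The map $T$ preserves $\K_i$, and $T|_{\K_i}$ is determined by these data, so it commutes with $L_X$. Hence, if a section $D$ of $A_i$ covers $X$, then $D(e_js)=e_j[X,s]$ for $s\in\Gamma(\K_j)$. Since $X$ is locally in $\X_j$, this proves $A_i\subset A_j$. On $\A/A_i$, the map $\Pi_j$ induces the orthogonal projection onto the invariant subbundle $A_j/A_i$. By (2), $\Pi_j$ is $i$-invariant.

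To continue, choose a basic function $\chi:M_j\to[0,1]$, supported in $U_j$ and equal to $1$ on a saturated open neighbourhood $U_j'$ of $\Sigma_j$. Let $\beta$ be an invariant metric on $\A/A_j$, given by Lemma \ref{lem:bott} and viewed as a bilinear form on $\A$. On $U_j$ put
\[
\psi_{j+1}=\psi_j\big((1-\chi)\id+\chi T\big),\qquad
\gamma_{j+1}=\gamma_j(\Pi_j\cdot,\Pi_j\cdot)+(1-\chi)\,\gamma_j(Q_j\cdot,Q_j\cdot)+\chi\beta,
\]
and leave $\psi_j$ and $\gamma_j$ unchanged elsewhere.

For $i<j$, property (1) persists because $T|_{\K_i}$ commutes with $L_X$ and $X\chi=0$. Property (2) persists because $\Pi_j$ splits $\A/A_i$ invariantly and orthogonally as $A_j/A_i\oplus\A/A_j$, and we have only replaced the metric on the second summand by a basic convex combination of $A_i$-invariant metrics. For $i=j$, both properties hold on $U_j'$. We replace $U_j$ by $U_j'$.
\end{proof}

\subsection{Rescaling}

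The rescaling functions come from the following elementary lemma. A smooth function is \emph{flat} along a set if all its derivatives, including that of order zero, vanish there.

\begin{lemma}\label{lem:flat}
Let $r\ge0$ be a smooth function on a manifold, with zero set $Y$. For $k\in\mathbb N$, let $N_k$ be an open set and let $u_k\in C^\infty(N_k\setminus Y)$. Then there is a smooth function $\phi$ on $[0,\infty)$, flat at $0$ and positive elsewhere, such that all the functions $\phi(r)u_k$ and $\phi'(r)u_k$ extend smoothly to $N_k$ and are flat along $Y$.
\end{lemma}

\begin{proof}
Let $(\beta_\nu)_{\nu\in\mathbb N}$ be a locally finite partition of unity on $(0,\infty)$ by compactly supported functions. Extended by zero, $\beta_\nu(r)u_k$ and $\beta_\nu'(r)u_k$ are smooth on $N_k$ and vanish near $Y$. The spaces $C^\infty(N_k)$ and $C^\infty([0,\infty))$ are Fr\'echet. So by a diagonal argument there are constants $c_\nu>0$ such that the countably many series $\sum_\nu c_\nu\beta_\nu$, $\sum_\nu c_\nu\beta_\nu(r)u_k$ and $\sum_\nu c_\nu\beta'_\nu(r)u_k$ all converge in these spaces. Take $\phi=\sum_\nu c_\nu\beta_\nu$.
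\end{proof}

We now add a real parameter $\varepsilon$ and regard $\A$ as a Lie algebroid over $M\times\R$, with anchor tangent to the slices $M\times\{\varepsilon\}$. Invariance of an endomorphism is understood for each $\varepsilon$. Call an endomorphism $S$ of $\A$ over $M_j\times\R$ \emph{admissible} if it is invertible over the dense open set $\Sigma_m\times(\R\setminus\{0\})$ and the bracket
\[
[a,b]_S=S^{-1}[Sa,Sb]
\]
of any two smooth sections extends smoothly to $M_j\times\R$. By continuity, $[\cdot,\cdot]_S$ and the anchor $\rho S$ then define a Lie algebroid $\A^S$ on the vector bundle $\A$. By the Leibniz rule, it suffices to check admissibility on local frames.

\begin{proposition}\label{prop:rescale}
There are admissible endomorphisms $S_j$ over $M_j\times\R$, for $0\le j\le m$, with the following properties.
\begin{enumerate}[(a)]
\item At $\varepsilon=0$, the image of $\rho S_j$ is $T\F$ at every point of $M_j$.
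\item $S_j$ is $i$-invariant on $U_i\cap M_j$, for every $i\le j$.
\item $S_m=\Pi_m+\varepsilon Q_m$. For $j<m$, the difference $S_j-\Pi_j$ is flat along $\Sigma_j\times\R$.
\item For sections $b,b'$ of $\ker\Pi_j$, the bracket $[b,b']_{S_j}$ vanishes along $\Sigma_j\times\{0\}$.
\item Over $M_j\times\R$, the endomorphism $S_0$ is the composition of $S_j$ with an automorphism of the vector bundle $\A$. This automorphism identifies $\A^{S_0}$ with $\A^{S_j}$.
\end{enumerate}
\end{proposition}

\begin{proof}
We use downward induction on $j$. If $j<m$, put $S'=S_{j+1}$ and
\[
f=\chi\,\phi(r_j)+1-\chi.
\]
Here $\chi:M_j\to[0,1]$ is basic, supported in $U_j$ and equal to $1$ near $\Sigma_j$, and $\phi$ will be chosen below by Lemma \ref{lem:flat}. So $f$ is basic and vanishes exactly on $\Sigma_j$. If $j=m$, put $S'=\id$ and $f=\varepsilon$. In both cases define
\[
T_j=\Pi_j+fQ_j\ \text{ on }U_j,\qquad T_j=\id\ \text{ on }M_j\setminus U_j,\qquad S=S'T_j.
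\]
For $j<m$, this defines $S$ over $M_{j+1}\times\R$. There $T_j$ is invertible, so $S$ is admissible and $\rho S$ has the same image as $\rho S'$.

We compute the bracket over $U_j$. Let $a,a'$ be local sections of $A_j$ and let $b,b'$ be local sections of $\ker\Pi_j$. Since $S'$ is $j$-invariant, we have $Sa=a$ and $Sb=fS'b$, and
\[
c=[a,S'b]-S'Q_j[a,b]
\]
is a section of $A_j$, smooth wherever $S'$ is defined. Using $\rho(a)f=0$, we get
\begin{align*}
[Sa,Sb]&=fS'Q_j[a,b]+fc,\\
[Sb,Sb']&=f^2S'[b,b']_{S'}+f\,df(\rho S'b)\,S'b'-f\,df(\rho S'b')\,S'b.
\end{align*}
Therefore
\begin{equation}\label{eq:brackets}
\begin{aligned}
{}[a,a']_S&=[a,a'],\\
[a,b]_S&=Q_j[a,b]+fc,\\
[b,b']_S&=f^2\,\Pi_j[b,b']_{S'}+f\,Q_j[b,b']_{S'}+df(\rho S'b)\,b'-df(\rho S'b')\,b.
\end{aligned}
\end{equation}
For $j=m$ these expressions are smooth, so $S_m=S$ is admissible and satisfies (d).

Let $j<m$. Cover $\Sigma_j$ by countably many open sets on which $\chi=1$ and which carry frames adapted to $A_j\oplus\ker\Pi_j$. The coefficients of $S'Q_j$, $c$, $[b,b']_{S'}$ and $dr_j(\rho S'b)$ in these frames form a countable family of functions. They are smooth off $\Sigma_j\times\R$ and do not depend on $\phi$. Choose $\phi$ for this family by Lemma \ref{lem:flat}. Then $S-\Pi_j=fS'Q_j$, the term $fc$, and the whole last line of \eqref{eq:brackets} extend smoothly and are flat along $\Sigma_j\times\R$. So $S$ extends to an admissible $S_j$ over $M_j\times\R$ satisfying (c) and (d).

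Property (a) holds over $\Sigma_j$ because $\rho(A_j)=T\F$ there, and over $M_{j+1}$ by induction. For (b), $T_j$ is $i$-invariant for $i\le j$ by Proposition \ref{prop:nested}, and so is $S'$. Hence $S_j$ is $i$-invariant on a dense open subset of $U_i\cap M_j$, and then on all of it by continuity. Finally, $S_0=S_jT_{j-1}\cdots T_0$ over $M_j\times\R$, and $T_0,\dots,T_{j-1}$ are invertible there. This is (e).
\end{proof}

The restriction of $\A^{S_0}$ to $M\times\{0\}$ is a Lie algebroid over $M$ whose anchor has image $T\F$ at every point. Any vector bundle over $M$ is generated by finitely many sections, so this already proves Corollary \ref{cor:module}.

\section{Lie Groupoid Structure}\label{sec:groupoid}

\subsection{Integration}

Let $p:\Fr\to M$ be the orthonormal frame bundle of $V$, so that $p^*\A=T\Fr$. As in \cite{AIMS}, we integrate on the frame bundle and then divide by $O(n)$. The endomorphism $S_0$ lifts to an invariant endomorphism of $T\Fr$ over $\Fr\times\R$. It is the anchor of the action algebroid $p^*\A^{S_0}$, and it is injective over a dense open set. This injectivity is the reason for introducing $\varepsilon$.

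Let $\cH\rightrightarrows\Fr\times\R$ be the groupoid given by Theorem \ref{thm:debord}. By uniqueness, $O(n)$ acts on $\cH$ by automorphisms. The action is smooth: near any arrow, $\cH$ is parametrized by the source and by products of exponentials of invariant sections, and in such a parametrization $O(n)$ acts only on the source. The submanifold $\Fr\times\{0\}$ is invariant, so $\cH$ restricts to a source-connected Lie groupoid $\cH_0\rightrightarrows\Fr$. It is saturated over $M$ in the sense that $p$ maps its orbits into leaves of $\F$.

\begin{proposition}\label{prop:hausdorff}
The groupoid $\cH_0$ is Hausdorff.
\end{proposition}

\begin{proof}
Let $k\in\cH_0$ be a limit of units of $\cH_0$. We show that $k$ is a unit. We have $s(k)=t(k)=x$, with $p(x)\in\Sigma_j$ for some $j$. By Proposition \ref{prop:rescale}(e), over $M_j$ we may describe the Lie algebroid by $S=S_j$.

The subbundle $p^*A_j\subset T\Fr$ is tangent to a regular foliation $\D$ of $p^{-1}(U_j)$, which is Riemannian by Lemma \ref{lem:bott}. The anchor $S$ is the identity on $T\D$. So, for each $\varepsilon$, a path $c$ in a leaf of $\D$ is an algebroid path. It integrates to an arrow $\hat c\in\cH$, which depends smoothly on $c$ and $\varepsilon$.

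By Proposition \ref{prop:rescale}(c) and (d), the orbit of $x$ is its $\D$-leaf, and the isotropy Lie algebra at $x$ is the abelian algebra $(p^*\ker\Pi_j)_x$. Join $1_x$ to $k$ by a path in the source fiber. The targets of this path form a loop $c$ in the $\D$-leaf, and $k\hat c^{-1}$ lies in the identity component of the isotropy group. Thus
\[
k=\exp(b)\,\hat c,\qquad b\in(p^*\ker\Pi_j)_x.
\]

\emph{Step 1: the loop $c$ has trivial holonomy.} Since $\D$ is Riemannian, it suffices to consider the linear holonomy, which is the parallel transport in the representation \eqref{eq:bott}. The path $c$ is closed in the frame bundle, so the parallel transport in $V$ is the identity. The same therefore holds in the first three summands of \eqref{eq:bott}.

For the last summand, consider the subbundle $N\subset T^*\Fr$ over $p^{-1}(U_j)$ spanned by the forms $d(y\circ\pi_j\circ p)$, with $y$ a local basic function on $\Sigma_j$. It is dual to the pullback of $\nu(\F|_{\Sigma_j})$. The functions $y\circ\pi_j\circ p$ are locally constant on the orbits of $\cH_0$. Hence, for an arrow $h$ of $\cH_0$ and $\zeta\in N_{t(h)}$, there is a unique covector $h^*\zeta$ with $t^*\zeta=s^*(h^*\zeta)$ at $h$. Since $\cH_0$ is source-connected, $h^*\zeta\in N_{s(h)}$. This defines a smooth representation of $\cH_0|_{p^{-1}(U_j)}$ on $N$. By continuity $k$ acts trivially. So does $\exp(b)$, because the corresponding flow fixes $x$ and preserves the functions $y\circ\pi_j\circ p$. Hence $\hat c$ acts trivially on $N_x$. This action is dual to the parallel transport in the last summand, and Step 1 follows.

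\emph{Step 2: $\hat c$ is a unit.} By Step 1, $c$ extends to a smooth family of loops $c_w$ in leaves of $\D$, based at the points $w$ near $x$. The map $(w,\varepsilon)\mapsto\hat c_w\in\cH$ is a local section of $s$ on which $t=s$. By Theorem \ref{thm:debord} it consists of units. So $k=\exp(b)$.

\emph{Step 3: $b=0$.} Let $z$ be a submersion from a neighbourhood of $x$ to $\R^q$ whose fibers are plaques of $\D$. For $\beta\in\R^q$, let $b_\beta$ be the section of $p^*\ker\Pi_j$ that projects under $z$ to the constant field $\beta$. Write $b=b_{\beta_0}(x)$. Let $\alpha\mapsto a_\alpha$ be a local trivialization of $T\D$. Since $Sb_\beta$ vanishes at $(x,0)$, the map
\[
\Phi(w,\varepsilon,\alpha,\beta)=\big(\exp(a_\alpha)\exp(b_\beta)\big)(w,\varepsilon)\in\cH
\]
is defined near $(x,0,0,\beta_0)$, and it sends this point to $k$. It is a local diffeomorphism there. Indeed, $s\circ\Phi=(w,\varepsilon)$, the variable $\beta$ parametrizes the isotropy group locally because its Lie algebra is abelian, and $\alpha$ parametrizes the orbit.

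Every neighbourhood of $k$ in $\cH$ contains units, and hence contains units at points where $S$ is invertible. So there is a sequence $(w_l,\varepsilon_l,\alpha_l,\beta_l)\to(x,0,0,\beta_0)$ which $\Phi$ maps to units, with $S$ invertible at $(w_l,\varepsilon_l)$.

The field $b_\beta$ is parallel for the Bott connection of $\D$, and $S$ is $j$-invariant. So, for fixed $\varepsilon$, the field $Sb_\beta$ projects under $z$ to a vector field $Y_{\beta,\varepsilon}$ near $z(x)$. By Proposition \ref{prop:rescale}(c), $Y_{\beta,0}$ and its first derivatives vanish at $z(x)$. The flow of $a_\alpha$ preserves $z$. Hence the trajectory $\gamma_l:[0,1]\to\R^q$ of $Y_{\beta_l,\varepsilon_l}$ starting at $z(w_l)$ is closed. For large $l$ it stays in a ball on which $Y_{\beta_l,\varepsilon_l}$ has Lipschitz constant at most $\frac12$.

We now use the standard lower bound for periods \cite{Yorke}. Since $\int_0^1\dot\gamma_l=0$,
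\[
\max_t|\dot\gamma_l(t)|\le\max_{t,t'}|\dot\gamma_l(t)-\dot\gamma_l(t')|\le\tfrac12\max_{t,t'}|\gamma_l(t)-\gamma_l(t')|\le\tfrac12\max_t|\dot\gamma_l(t)|.
\]
So $\gamma_l$ is constant, which means that $Sb_{\beta_l}\in T\D$ at $(w_l,\varepsilon_l)$. At this point $S$ is invertible and equal to the identity on $T\D$. Thus $b_{\beta_l}\in T\D$, and so $\beta_l=0$. Therefore $\beta_0=0$ and $k=1_x$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}

The compact group $O(n)$ acts freely on $\cH_0$ by automorphisms. By Proposition \ref{prop:hausdorff},
\[
\G=\cH_0/O(n)\rightrightarrows M
\]
is a Hausdorff Lie groupoid. Its source fibers are those of $\cH_0$, so they are connected. Its Lie algebroid is the restriction of $\A^{S_0}$ to $M\times\{0\}$, with underlying bundle $\A\cong TM\oplus\wedge^2TM$. By Proposition \ref{prop:rescale}(a) the anchor has image $T\F$ at every point. Hence the orbits of $\G$ are the leaves of $\F$. \qed

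\subsection{Proof of Theorem \ref{thm:linear}}

Let $B\subset\Sigma_j$ be a closed saturated submanifold. The Lie algebroid of $\G|_B$ acts on $\nu B$ through the linearizations along $B$ of the vector fields in the image of the anchor of $\G$. All these fields are tangent. Every tangent field annihilates $d(\cdot,B)^2$, so its linearization along $B$ preserves the norm of $\nu B$. As $\G$ is source-connected, the normal representation is orthogonal.

It remains to show that every tangent field $Y$ has the same linearization along $B$ as some field in the image of the anchor. Let $X\in\X_j$ be the linearization of $Y$ along $\Sigma_j$, transported to $U_j$ by $\tau_j$. It is the anchor of a section of $A_j$, so by Proposition \ref{prop:rescale}(b) and (e) it lies, over $U_j$, in the image of the anchor of $\G$. The field $Y-X$ vanishes on $\Sigma_j$. At each point of $\Sigma_j$, its derivative kills $T\Sigma_j$ and takes values in $T\Sigma_j$. So the linearization of $Y-X$ along $B$ is an endomorphism of $\nu B$ with square zero. It is also skew-symmetric, because $Y-X$ is tangent. Hence it vanishes. \qed

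\begin{remark}
We used completeness to obtain saturated tubes and basic cutoff functions. By restriction, Theorem \ref{thm:main} also holds on any open subset of a complete SRF. It holds near each point of an arbitrary SRF as well, since a SRF is locally diffeomorphic to its infinitesimal foliation on a Euclidean space \cite[Chapter 6]{Molino}. We make no global claim for general incomplete metrics.
\end{remark}

\section{An Orbit-like Foliation without a Proper Groupoid}\label{sec:proper}

In this section we prove Theorem \ref{thm:proper}. The example is one of the isoparametric foliations of Ferus, Karcher and M\"unzner \cite{FKM}.

\subsection{The foliation}

Let $J_0,\dots,J_8$ be anticommuting symmetric involutions of $\R^{32}$, obtained as the direct sum of two equal copies of such a system on $\R^{16}$. The matrices $J=\sum c_iJ_i$ with $\sum c_i^2=1$ form a sphere $S^8$. Their $+1$-eigenspaces form a vector bundle $\xi\to S^8$. It is twice a generator of $\widetilde{KO}(S^8)=\mathbb Z$ \cite{ABS}, so it is not stably trivial.

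By \cite{FKM}, the level sets of $F(x)=\sum_i\langle J_ix,x\rangle^2$ on $S^{31}$ form a SRF $\F$ of codimension one with the following properties. It has two singular leaves: $M_+=F^{-1}(0)$, of codimension $9$, and $M_-=F^{-1}(1)$, of codimension $8$. The leaf $M_-$ is the unit sphere bundle of $\xi$. The unit normals of $M_+$ at $x$ are the vectors $Jx$, $J\in S^8$. The normal geodesics define a retraction
\[
r:S^{31}\setminus M_+\to M_-,\qquad r(\cos t\,x+\sin t\,Jx)=(x+Jx)/\sqrt2\in\xi_J\qquad(0<t\le\pi/4).
\]
The reduced infinitesimal foliations at the singular leaves consist of concentric spheres, so $\F$ is orbit-like.

Put $\mathcal V=r^*\nu M_-$. The bundle $TM_-$ is stably isomorphic to the pullback of $\xi$, and $\nu M_-$ is its stable inverse. The map $r$ sends a normal sphere of $M_+$ to a section of $M_-\to S^8$. Hence
\begin{equation}\label{eq:nontrivial}
\mathcal V\text{ is not stably trivial on a normal sphere of }M_+.
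\end{equation}

\subsection{Proof of Theorem \ref{thm:proper}}

Suppose that $\F$ is the orbit foliation of a proper Lie groupoid $\G$. As the base is compact, so is $\G$. Its source-connected component is then open and closed, so we may assume that the orbits are the leaves. By the linearization theorem for groupoids with proper source map \cite[Corollary 2]{CS}, each leaf $L$ has arbitrarily small invariant neighbourhoods over which $\G$ is isomorphic to $\G|_L\ltimes\nu L$, by an isomorphism that is the identity on $\G|_L$. By compactness, we may give $\nu L$ an invariant metric.

Consider the following property of a regular leaf $L$.
\begin{enumerate}
\item[$(*)$] There is a representation $\eta$ of $\G|_L$ of rank $7$ such that $\eta\oplus\R\cong\mathcal V|_L$ as vector bundles.
\end{enumerate}

Property $(*)$ holds for the leaves near $M_-$. Indeed, in the linear model the pullback of $\nu M_-$ is an orthogonal representation of rank $8$, and its tautological section is invariant. Off $M_-$, let $\eta$ be the orthogonal complement of this section. The projection of the linear model is homotopic to $r$, so $\eta\oplus\R\cong\mathcal V$.

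At a regular leaf $L$ the normal representation preserves $dF$, so it is trivial, and near $L$ the groupoid is the product $\G|_L\times\R$. So the validity of $(*)$ is locally constant on the interval of regular leaves. Hence $(*)$ holds for all regular leaves.

Now work in the linear model around $M_+$. Let $K$ be the isotropy group at $x\in M_+$, acting on $\nu_xM_+\cong\R^9$. The nearby leaves have codimension one, so $K$ is transitive on the unit sphere $S\subset\nu_xM_+$. By Montgomery and Samelson \cite{MoSa}, the only compact connected subgroup of $SO(9)$ that is transitive on $S^8$ is $SO(9)$ itself. As the Lie algebra of $K$ is reductive, there is a homomorphism $\mathrm{Spin}(9)\to K$ inducing the standard action on $S$.

The sphere $S$ lies in a regular leaf. The restriction to $S$ of the representation $\eta$ in $(*)$ is $K$-equivariant, so
\[
\eta|_S\cong\mathrm{Spin}(9)\times_{\mathrm{Spin}(8)}\R^7.
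\]
But $\mathrm{Spin}(8)$ has no nontrivial representation of dimension less than $8$. So $\eta|_S$ is trivial, and hence so is $\mathcal V|_S$. On the other hand, $S$ bounds a disc that meets $M_+$ transversally at a single point. Up to orientation, it is therefore homotopic in $S^{31}\setminus M_+$ to a normal sphere of $M_+$. This contradicts \eqref{eq:nontrivial}. \qed

\end{document}
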